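# Finite type invariants recognize closed braids in a solid torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** If a link in a solid torus is not isotopic to a closed braid, then some rational Vassiliev invariant vanishes on all closed braids but not on this link. This follows from a criterion for links whose components have winding number 1: such a link is a closed braid if and only if its coloured Jones polynomials are monic of the expected degree. In particular, Vassiliev invariants distinguish every braid from all other tangles. The proof turns recurrences of the $R$-matrix state sum into embedded surfaces.

## 1. Introduction

### 1.1. Motivation and summary

Fiedler and Kurlin [FK] describe isotopies of links in a solid torus by eleven moves on trace graphs. For closed braids two of the moves suffice, and isotopy becomes conjugacy in a braid group. So the first question about a link in a solid torus is whether its extrema can be removed. The discriminants used in [FK, F] also define Vassiliev invariants, whose completeness is an open problem. We show that *Vassiliev invariants always decide whether a link is a closed braid*, see Theorem 1.4.

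The closest earlier result is due to Grigsby and Ni [GN], who detect braids and closed braids by sutured Khovanov homology. Their theorem does not pass to polynomial invariants, because terms can cancel in the Euler characteristic. Such cancellation occurs in Ren's counterexample [R] to the wrapping number conjecture. Bar-Natan [BN] proved that Vassiliev invariants of string links separate pure braids from each other. Theorem 1.5 separates them from all other string links.

For one strand our criterion says that the coloured Jones polynomials detect the unknot. That case, together with the disc theorem in Proposition 3.4, is a step of the argument and is proved in full. Our subject is the passage to several strands, where one must construct a whole fibration.

### 1.2. Basic definitions

Links are smooth and oriented. The solid torus $V=D^2\times S^1$ is the exterior of an unknot $A\subset S^3$, the *axis*. We write $\mathbb N=\{1,2,\dots\}$.

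**Definition 1.1.** A link in $V$ is a *closed braid* if its projection to $S^1$ has positive derivative. It is *pure* if every component has winding number 1. A *string tangle* consists of disjoint arcs in $D^2\times[0,1]$ running from the marked points of the bottom to those of the top, with any permutation. A *Vassiliev invariant* is a $\mathbb Q$-valued isotopy invariant whose alternating sum over the resolutions of sufficiently many double points always vanishes. ■

Put
$$\{a\}=q^{2a}-q^{-2a},\qquad [a]=\{a\}/\{1\},\qquad \{a\}!=\{1\}\cdots\{a\}.$$
The *colour* $n\in\mathbb N$ is the $n$-dimensional irreducible module of quantum $sl_2$. We use the coloured Jones polynomial $J$ of framed links [RT, KM]. The unknot has value $[n]$, a positive twist acts by $q^{n^2-1}$, and components of colour 1 can be erased. Framings are zero unless stated otherwise.

Colour the axis by $m$ and a link $L=L_1\cup\dots\cup L_r\subset V$ by $n=(n_1,\dots,n_r)$. Decomposing the strands through a meridian disc into irreducible modules gives a finite sum
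$$J_{A\cup L}(m,n)=\sum_{k\ge1}c_k(L;n)\,[km].$$
The coefficients $c_k$ are invariants of $L$. For $q=e^h$ their Taylor coefficients in $h$ are Vassiliev invariants, since a crossing change alters the $R$-matrix by $O(h)$.

A coloured string tangle $T$ defines a matrix over $\mathbb Z[q^{\pm1}]$. It multiplies the product of the highest weight vectors by a scalar $c_T(n)$.

### 1.3. Monic links

**Definition 1.2.** Put $\kappa(n)=1+\sum(n_i-1)$. A pure link $L\subset V$ is *monic* if, for all $n$, the coefficient $c_{\kappa(n)}(L;n)$ is a unit of $\mathbb Z[q^{\pm1}]$ and $c_k(L;n)=0$ for $k>\kappa(n)$. ■

**Theorem 1.3.** *A pure link in $V$ is isotopic to a closed braid if and only if it is monic.*

**Theorem 1.4.** *Let $L\subset V$ be any link that is not isotopic to a closed braid. Then some Vassiliev invariant of links in $V$ vanishes on all closed braids and does not vanish on $L$.*

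**Theorem 1.5.** *For a string tangle $T$ the following are equivalent:*

- **(a)** *$T$ is isotopic to a braid;*
- **(b)** *for all colours, the matrix of $T$ is invertible over $\mathbb Z[q^{\pm1}]$;*
- **(c)** *for all colours, $c_T(n)$ is a unit of $\mathbb Z[q^{\pm1}]$.*

*If $T$ has the same Vassiliev invariants as a braid $\beta$, then $T$ is isotopic to $\beta$.*

The order of the invariant in Theorem 1.4 must depend on $L$. Indeed, one can tie into a closed braid a non-trivial knot that is invisible up to any given order [O]. We do not address whether Vassiliev invariants separate closed braids from each other.

### 1.4. Scheme of proofs

The *first* step, in section 2, is algebraic. From the degree of a $q$-hypergeometric sum we obtain a solution of piecewise linear equations and an inequality. No assumption on cancellation in the sum is needed. The tools are versions of Bernstein's growth argument [B] and of the Kashiwara–Malgrange filtration, in the $q$-holonomic setting of [Sa, GL].

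The *second* step, in section 3, reads such a solution as a surface in the five-term decomposition of a link exterior [CM]. The inequality forces the surface to be a disc. The idea that degrees of coloured Jones polynomials should come from surfaces is that of the slope conjectures [G, KT].

The *third* step, in section 4, uses the leading coefficient. It lets us tilt a meridian disc in two opposite directions around one strand, as one can inside a fibred face of the Thurston norm [T]. The two tilted surfaces together straighten that strand.

## 2. Exponents of $q$-hypergeometric sums

### 2.1. Terms, exponents and directions

Let $\Bbbk$ be the algebraically closed field of complex Puiseux series in $q$.

**Definition 2.1.** Let $\xi=(m,n,k)\in\mathbb Z\times\mathbb Z^r\times\mathbb Z^d$. Take a quadratic polynomial $Q(\xi)$ and affine functions $\ell_0,\dots,\ell_S$, all with integer coefficients. Call each index $s\ge1$ either a *numerator*, with $\varepsilon_s=\delta_s=1$, or a *denominator*, with $\varepsilon_s=-1$ and $\delta_s=0$.

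Let $\Pi$ be the set where $\ell_s\ge0$ for all denominators. Assume that $\Pi$ is finite over each $(m,n)$, and that $\ell_s\ge0$ on $\Pi$ for all $s\ge1$. The corresponding *term* is
$$F(\xi)=(-1)^{\ell_0}q^{Q}\prod_{s\ge1}(\{\ell_s\}!)^{\varepsilon_s}$$
on $\Pi$, and zero elsewhere. Its *sum* is $J(m,n)=\sum_kF(m,n,k)$. ■

Let $t$ be multiplication by $q^m$ and let $\sigma$ be the shift $m\mapsto m+1$, so that $\sigma t=qt\sigma$. We abbreviate $(q^{n_1},\dots,q^{n_r})$ to $q^n$.

**Definition 2.2.** Let $D(n)$ be an affine function with integer coefficients. Consider the operators
$$P=b+t^{-1}b_1+\dots+t^{-i}b_i,\qquad b,b_1,\dots,b_i\in\Bbbk[\sigma^{\pm1},q^{\pm n}],$$
such that $PJ(m,n)=0$ for all $n\in\mathbb N^r$ and all large $m$. We call $D$ an *exponent* of $J$ if, for each such $P$, the substitution $\sigma=q^{D(n)}$ makes $b$ identically zero. ■

If $J(m,n)$ is a Laurent polynomial in $q^m$ of degree exactly $D(n)$ for every $n$, then $D$ is an exponent. This follows by taking the top coefficient of $PJ$.

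**Definition 2.3.** Write $\ell_s[w]=\partial_w\ell_s$. A *direction* $(w,y)$ consists of a rational vector $w=(w_m,0,w_k)$ with $w_m\ge0$ and rational numbers $y_s\ge0$ such that $y_s\ell_s[w]=0$ for all $s\ge1$. It defines the affine function
$$\Omega_{w,y}(\xi)=\partial_wQ(\xi)+\sum_{s\ge1}\varepsilon_s\Big(|\ell_s[w]|\,(2\ell_s(\xi)+1)-y_s(\ell_s(\xi)+\delta_s)\Big).$$
The direction is *balanced* if $\Omega_{w,y}$ does not depend on $k$. A direction $(w',y')$ is *subordinate* to $(w,y)$ if, for every $s\geq 1$,

- $\ell_s[w']\ne0$ implies $\ell_s[w']\,\ell_s[w]>0$;
- $y'_s>0$ implies $y_s>0$. ■

**Proposition 2.4.** *Let $D$ be an exponent of the sum of a term. Then there is a direction $(w,y)$ with $w_m>0$ such that*

**(a)** *$\Omega_{w,y}=w_m(D(n)+\theta)$ for a constant $\theta\ge0$;*

**(b)** *every balanced direction $(w',y')$ subordinate to $(w,y)$ with $w'_m=0$ is zero.*

The proof occupies the rest of this section.

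### 2.2. The module of a deformed term

Introduce variables $Y_1,\dots,Y_S$. Define $f(a,Y)$ for $a\in\mathbb Z$ by
$$f(0,Y)=1,\qquad f(a,Y)=(q^{2a}Y^2-q^{-2a}Y^{-2})\,f(a-1,Y).$$
At $Y=1$ it equals $\{a\}!$ for $a\ge0$ and has a pole for $a<0$. On the whole lattice put
$$\Phi(\xi)=(-1)^{\ell_0}q^Q\prod_s f(\ell_s,Y_s)^{\varepsilon_s}\in\Bbbk(Y).$$

The following invertible operators act on functions from the lattice to $\Bbbk(Y)$:

- multiplication by $q^{\xi_i}$ and by $Y_s$;
- the shifts $T_v$ of the argument $\xi$ by integer vectors $v$;
- the operator $B_s$, which replaces $Y_s$ by $qY_s$ and then multiplies by $f(1,Y_s)^{\varepsilon_s}$.

They commute up to powers of $q$ and define an action of a quantum torus $\mathcal A$. In $\Phi$, the operator $B_s$ replaces $\ell_s$ by $\ell_s+1$. With $Z_s=q^{\ell_s+\delta_s}Y_s$ we therefore have
$$B_s^{\varepsilon_s}\Phi=(Z_s^2-Z_s^{-2})\Phi,\tag{1}$$
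$$T_v\Phi=\pm q^{Q(\xi+v)-Q(\xi)}\prod_sB_s^{\ell_s[v]}\,\Phi.\tag{2}$$

Let $E=(E_1,\dots,E_d)$ be the unit shifts in $k$. Define commutative rings
$$R=\Bbbk[E^{\pm1},q^{\pm n},Y^{\pm1}],\qquad C=R[\sigma^{\pm1}],\qquad \mathbb K=\operatorname{Frac}R.$$
The ring $R$ commutes with $t$ and $\sigma$. The skew polynomial ring $\mathcal V=C\langle t^{-1}\rangle$ is Noetherian. Put
$$\mathcal W=\mathbb K\langle t^{\pm1},\sigma^{\pm1}\rangle,\qquad M=\mathbb K\otimes_R\mathcal A\Phi.$$
Monomials of $\mathcal A$ normalize $R$, $C$ and $\mathcal V$, so $M$ is an $\mathcal A$-module. Conjugation by monomials rescales the generators of $C$ by arbitrary independent integer powers of $q$.

**Lemma 2.5.** *The $\mathcal W$-module $M$ is finitely generated, and each of its elements is killed by a non-zero element of $\mathcal W$.*

*Proof.* Let $d^*=r+d+S$ be the number of generators of $R$. Let $\mathcal A_N$ be spanned by the monomials with all exponents at most $N$ in absolute value.

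By (1) and (2), every element of $\mathcal A_N\Phi$ is $\Phi$ times a rational function of the $d^*+1$ variables $q^\xi,Y$. Over a common denominator these functions have degree $O(N)$. Hence $\dim_\Bbbk\mathcal A_N\Phi=O(N^{d^*+1})$.

Suppose that $\rho$ elements of $\mathcal A_N\Phi$ are $\mathbb K$-independent in $M$. Multiplying them by monomials of $R$ gives at least $\rho N^{d^*}$ elements of $\mathcal A_{2N}\Phi$ that are $\Bbbk$-independent. Thus $\dim_{\mathbb K}\mathbb K\mathcal A_N\Phi=O(N)$. There are more than $N^2$ monomials $t^i\sigma^j$ in $\mathcal A_N$, which proves the second claim.

Taking determinants in $\sigma t=qt\sigma$ shows that $\mathcal W$ has no non-zero finite-dimensional modules. So in any $\mathcal W$-module these monomials, applied to a non-zero vector, span at least $N$ dimensions. A chain of $\rho$ strict inclusions of submodules of $M$ then gives $\dim_{\mathbb K}\mathbb K\mathcal A_{N+c}\Phi\ge\rho N$ for some $c$ and all $N$. Hence $\rho$ is bounded and $M$ has finite length. □

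We also need a form of the Artin–Rees lemma.

**Lemma 2.6.** *Let $\mathcal L'\subset\mathcal L\subset M$ be finitely generated modules over $\mathcal V$, or over $\mathbb K\mathcal V$. Then $\mathcal L'\cap t^{-N}\mathcal L\subset t^{-1}\mathcal L'$ for large $N$.*

*Proof.* The submodules $\{x\in\mathcal L:t^{-N}x\in\mathcal L'\}$ increase with $N$ and so stabilize. For large $N$, the condition $t^{-N}x\in\mathcal L'$ therefore implies $t^{1-N}x\in\mathcal L'$. □

### 2.3. From special to generic parameters

Put $\Lambda=\mathcal V\Phi\subset M$. The quotient $\Lambda/t^{-1}\Lambda$ is a cyclic $C$-module, which we write as $C/I$. For $\theta\in\mathbb Q$, let $\mathfrak n_\theta$ be the kernel of
$$C\to\Bbbk[q^{\pm n}],\qquad E,Y\mapsto1,\quad \sigma\mapsto q^{D(n)+\theta}.$$

**Lemma 2.7.** *There are an integer $\theta\ge0$ and a non-zero prime ideal $\mathfrak p$ such that $I\subset\mathfrak p\subset\mathfrak n_\theta$ and $\mathfrak p\cap R=0$.*

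*Proof.* **Step 1: $I\subset\mathfrak n_0$.** Let $b\in I$. There are $P\in b+t^{-1}\mathcal V$ and a non-zero $g\in R$ such that $gP\Phi=0$ as a function on the lattice.

Set the variables $Y_s$ equal to 1 one at a time, denominators first. Before each substitution, cancel from $g$ the largest possible power of $Y_s-1$. The function $\Phi$ is regular at every stage: after the denominators have been treated, it is supported on $\Pi$, where the numerators have no poles.

We obtain $g_1(E,q^n)\,P|_{Y=1}F=0$ with $g_1\ne0$. Let $g_2(q^n)$ be a non-zero coefficient of $g_1$ as a polynomial in $E$. A non-zero polynomial in $E$ acts injectively on finitely supported functions of $k$. Hence $g_2P|_{Y=1}F=0$. Summing over $k$ gives $g_2P|_{E=Y=1}J=0$, so $b\in\mathfrak n_0$ by Definition 2.2.

**Step 2: $I\subset\mathfrak n_\theta$ for only finitely many $\theta$.** Let $\mathcal L$ be the $\mathcal V$-span of a finite set of generators of the $\mathcal W$-module $M$. For each generator take a non-zero annihilating operator, clear its denominators, and keep its top coefficient in $t$. The product $b\in C$ of these coefficients is non-zero and satisfies $b\mathcal L\subset t^{-1}\mathcal L$.

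Replacing $\mathcal L$ by $a\mathcal L$ for a monomial $a$ replaces $b$ by $aba^{-1}$. Tuples of powers of $q$ are Zariski dense, so we can arrange that $b|_{E=Y=1}\ne0$. After also multiplying $\mathcal L$ by a power of $t$, we have $g\Phi\in\mathcal L$ for some non-zero $g\in R$.

The product of the elements $t^{-i}bt^i$, $0\le i<N$, maps $\mathcal L$ into $t^{-N}\mathcal L$. Apply Lemma 2.6 to $g\Lambda\subset\mathcal L$. Since $g\Lambda\cong\Lambda$, this product lies in $I$ for large $N$. Its restriction to $E=Y=1$ is non-zero, which proves Step 2.

**Step 3.** Take the largest integer $\theta\ge0$ with $I\subset\mathfrak n_\theta$, and write $\mathfrak n=\mathfrak n_\theta$. The $C$-module $t^{-i}\Lambda/t^{-i-1}\Lambda$ has $\mathfrak n$ in its support exactly when $I\subset\mathfrak n_{\theta+i}$. Thus $(t^{-1}\Lambda)_{\mathfrak n}=(t^{-N}\Lambda)_{\mathfrak n}$ for all $N\ge1$.

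For any non-zero $g\in R$ and large $N$, Lemma 2.6 gives
$$(g\Lambda\cap t^{-1}\Lambda)_{\mathfrak n}=(g\Lambda\cap t^{-N}\Lambda)_{\mathfrak n}\subset(g\,t^{-1}\Lambda)_{\mathfrak n}.$$
Since $g$ is injective on $\Lambda$, it is injective on the non-zero ring $(C/I)_{\mathfrak n}$. This ring therefore stays non-zero after inverting all such $g$. Any prime ideal of the resulting ring gives the required $\mathfrak p$. It is non-zero because $I\ne0$. □

### 2.4. The leading component

**Lemma 2.8.** *There is a grading of $\mathcal A$ in which monomials are homogeneous, $C$ has degree $0$, and $\deg t>0$. There is also a graded $\mathcal A$-module, on which non-zero elements of $R$ act invertibly, with a homogeneous vector $\bar\Phi\ne0$ such that*

**(a)** *if $P\in\mathcal A$ kills $\Phi$, then the part of $P$ of highest degree kills $\bar\Phi$;*

**(b)** *the annihilator of $\bar\Phi$ in $C$ lies in $\mathfrak n_\theta$ for some rational $\theta\ge0$.*

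*Proof.* Call a finitely generated $\mathbb K\mathcal V$-module $\mathcal L\subset M$ a *lattice* if $\bigcup_i t^i\mathcal L=M$. By Lemma 2.5, lattices exist and $\mathcal L/t^{-1}\mathcal L$ has finite dimension over $\mathbb K$. Every lattice is contained in $t^i\mathcal L$ for some $i$.

Conjugation by powers of $t$ acts freely on the maximal ideals $\mathfrak q$ of $\mathbb K[\sigma^{\pm1}]$. So a given $\mathfrak q$ lies in the support of only finitely many quotients $t^i\mathcal L/t^{i-1}\mathcal L$. Consequently the localization
$$M(\mathfrak q)=(M/t^{-N}\mathcal L)_{\mathfrak q}$$
is independent of $\mathcal L$ and of large $N$. The ideals with $M(\mathfrak q)\ne0$ form finitely many orbits under $t$. A monomial $a$ takes lattices to lattices and so induces a bijection $M(\mathfrak q)\to M(a\mathfrak qa^{-1})$.

Take $\mathfrak p$ and $\theta$ from Lemma 2.7, and put $\mathfrak q=\mathbb K\mathfrak p$. By Lemma 2.6, for large $N$ the annihilator of $\Phi$ in $M/t^{-N}\mathcal L$ lies in $\mathbb KI\subset\mathfrak q$. So $\Phi$ has non-zero image in $M(\mathfrak q)$.

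The prime $\mathfrak p$ has height 1 and is generated by an irreducible Laurent polynomial $b$. Its orbit under the group $\mathbb Z^{d^*+1}$ of rescalings is a finite union of orbits under $t$. Its stabilizer therefore has rank at least $d^*$. Each element of the stabilizer multiplies $b$ by a scalar, so the exponents of $b$ lie on a line.

Since $\Bbbk$ is algebraically closed, $\mathfrak p=(X-c)$ for a primitive monomial $X\in C$ and some $c\in\Bbbk^*$. As $\mathfrak p\cap R=0$, we may assume that $X$ contains a positive power of $\sigma$.

Define the grading by $Xa=q^{\deg a}aX$. Put $M_i=M((X-cq^i))$. A monomial $a$ maps $M_i$ to $M_{i+\deg a}$, so $\bigoplus_iM_i$ is a graded $\mathcal A$-module.

Let $\Phi_i$ be the image of $\Phi$ in $M_i$. The eigenvalues of $X$ on $t^j\mathcal L/t^{j-1}\mathcal L$ are those on $\mathcal L/t^{-1}\mathcal L$ multiplied by $q^{j\deg t}$. Hence $\Phi_i=0$ for large $i$, whereas $\Phi_0\ne0$. Let $\bar\Phi=\Phi_i$ be the last non-zero component, so that $i\ge0$.

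Taking the highest component of $P\Phi=0$ proves (a). The annihilator of $\bar\Phi$ in $C$ lies in $(X-cq^i)\subset\mathfrak n_{\theta+i/\deg t}$, which proves (b). □

*Proof of Proposition 2.4.* Define $w$ and $y$ by
$$w_i=\deg q^{\xi_i},\qquad y_s=2|\ell_s[w]|-\deg B_s^{\varepsilon_s}.$$
Then $w_m>0$ and the $n$-coordinates of $w$ vanish.

A monomial cannot kill $\bar\Phi$, so the highest degree in (1) occurs at least twice. Since $\deg Z_s=\ell_s[w]$, this says that $y_s\ge0$ and $y_s\ell_s[w]=0$. The highest parts of (1) give
$$B_s^{\varepsilon_s}\bar\Phi=\pm Z_s^{\pm2}\bar\Phi\quad\text{if }\pm\ell_s[w]>0,\qquad Z_s^4\bar\Phi=\bar\Phi\quad\text{if }y_s>0.\tag{3}$$

For the same reason, both monomials in (2) have the same degree, and (2) holds for $\bar\Phi$. The equality of degrees reads $\deg T_v=\partial_v\Omega_{w,y}$. Shifts in $m$ and $k$ have degree 0, so $\Omega_{w,y}$ depends only on $n$.

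Let $(w',y')$ be subordinate to $(w,y)$, with $w'$ integral and all $y'_s$ divisible by 4. Put $\Omega'=\Omega_{w',y'}$ and $j_s=\ell_s[w']$. Iterating (3) gives
$$B_s^{j_s}\bar\Phi=\pm q^{\varepsilon_s|j_s|(2\ell_s+1+j_s)}Y_s^{2\varepsilon_s|j_s|}\bar\Phi.$$
Substitute this into (2) and use $Z_s^{-\varepsilon_sy'_s}\bar\Phi=\bar\Phi$. We get
$$T_{w'}\bar\Phi=\pm q^{\Omega'+\frac12\partial_{w'}\Omega'}\prod_sY_s^{\varepsilon_s(2|j_s|-y'_s)}\,\bar\Phi.\tag{4}$$

**(a)** Take $(w',y')=(4w,4y)$. Then $\partial_{w'}\Omega'=0$, and both operators in (4) belong to $C$. By Lemma 2.8b they agree modulo $\mathfrak n_\theta$. Hence $4w_m(D+\theta)=4\Omega_{w,y}$.

**(b)** Rescale $(w',y')$ so that (4) applies. Comparing degrees in (4) gives $\partial_w\Omega'=0$. Since $\Omega'$ does not depend on $k$ and $w_m>0$, it does not depend on $m$ either. As $w'_m=0$, both operators in (4) now belong to $R$. Their difference kills $\bar\Phi$, so they are equal. Thus $w'=0$ and then $y'=0$. □

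## 3. From the state sum to embedded surfaces

### 3.1. The coloured Jones polynomial as the sum of a term

In this section $A\cup L$ is any framed link in $S^3$, coloured by $(m,n)$. The component $A$ need not be unknotted, and $L$ may be empty.

Draw the link on $S^2$ as the closure of a braid word on at least two strands in which every generator occurs. An *arc* $\alpha$ is an edge of this 4-valent diagram, and $N_\alpha$ is its colour. A *state* gives each arc a weight $\mu_\alpha\in\{N_\alpha-1,N_\alpha-3,\dots,1-N_\alpha\}$.

At a crossing, use the index 1 for the overpassing strand and 2 for the underpassing strand. Mark outgoing weights by a prime. We require
$$\mu_1'=\mu_1+2\nu,\qquad \mu_2'=\mu_2-2\nu,\qquad \nu\ge0.$$
Put $\bar\mu_1=\mu_1+\nu$, $\bar\mu_2=\mu_2-\nu$ and $\langle x\rangle=\{(x-1)/2\}!$. A crossing of sign $e=\pm1$ has the factor
$$e^{\nu}\,q^{e(\bar\mu_1\bar\mu_2-\nu)}\,\frac{\langle N_1+\mu_1'\rangle\,\langle N_2-\mu_2'\rangle}{\{\nu\}!\;\langle N_1+\mu_1\rangle\,\langle N_2-\mu_2\rangle}.\tag{5}$$
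For $e=1$ this is the $R$-matrix of [KM, §2], whose variable $t$ is our $q$. Its inverse is obtained by $q\mapsto q^{-1}$.

Multiply the factors (5) by $q^{2\mu_\alpha}$ for every closing arc, and by a power of $q^{N^2-1}$ for each component to correct its framing. The sum over all states is $J(m,n)$.

For each arc and each sign, also insert $\langle N_\alpha\pm\mu_\alpha\rangle$ once as a numerator and once as a denominator. The denominators then cut out exactly the set of states. We obtain a term in the sense of Definition 2.1, whose summation variable is the integer flow $k_\alpha=(N_\alpha-1-\mu_\alpha)/2$ on the diagram.

Fix a direction $(w,y)$. **From now on $N_\alpha,\mu_\alpha,\nu,\bar\mu_i$ denote the derivatives of these functions along $w$**, and $d\mu_\alpha,d\nu,d\bar\mu_i$ denote their differentials. Thus $N_\alpha=w_m$ on $A$ and $N_\alpha=0$ on $L$.

For a factor $\langle N\pm\mu\rangle$ put $P_s=y_s/4$. For the factor $\{\nu\}!$ of a crossing put $g=y_s/4$. Then $P_s>0$ implies $|\mu_\alpha|=N_\alpha$, and $g\nu=0$.

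Since $\mu$ is a flow, we can give each region a number $r$ so that $\mu_\alpha$ is the number on the right of $\alpha$ minus that on its left. Let $\rho_\alpha$ be the sum of these two numbers, and put $M_\alpha=\max(N_\alpha,|\mu_\alpha|)$. Let $r_-$ and $r_+$ belong to the regions to the left and to the right of the whole braid.

At a crossing whose strands point north, let $\Sigma=r_N+r_S+r_E+r_W$ be the sum over its four corners. Then
$$r_N+r_S=\Sigma/2-e\nu,\qquad r_E+r_W=\Sigma/2+e\nu.\tag{6}$$
Choose rational numbers $o,u$ at this crossing with
$$o+u=\Sigma/2+|\nu|-2g.\tag{7}$$
Define the *heights* of the four adjacent ends of arcs by
$$a=o-\tfrac12(\rho+M)\ \text{ at overpassing ends},\qquad a=\tfrac12(\rho+M)-u\ \text{ at underpassing ends}.\tag{8}$$

**Lemma 3.1.** **(a)** *The direction is balanced if and only if the numbers $o,u$ can be chosen so that, on every arc,*
$$a_\alpha^{\rm head}-a_\alpha^{\rm tail}=2\sum_{s\text{ on }\alpha}\pm\varepsilon_sP_s,\tag{9}$$
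*where the sign is that of the factor $\langle N\pm\mu\rangle$.*

**(b)** *At the real point where all colours and all weights vanish,*
$$\tfrac12\Omega_{w,y}=r_+-r_--\sum_{\rm crossings}\max(e\nu,0)-\sum_sP_s.$$

**(c)** *If the direction is balanced, the coefficient of $n_i$ in $\Omega_{w,y}$ is $-2\sum_{s\text{ on }L_i}\varepsilon_sP_s$.*

*Proof.* **(a)** Write $|N_\alpha\pm\mu_\alpha|=M_\alpha\pm\Gamma_\alpha$. Let $\Delta_i$ denote the outgoing value minus the incoming value on strand $i$. Hold the colours fixed and leave aside the terms containing $P_s$. A crossing then contributes
$$e(\bar\mu_2\,d\bar\mu_1+\bar\mu_1\,d\bar\mu_2)-(2|\nu|-4g)\,d\nu+\tfrac12\Delta_1\big((\Gamma+M)d\mu\big)+\tfrac12\Delta_2\big((\Gamma-M)d\mu\big)$$
to $d\Omega_{w,y}$. The definition of the region numbers gives
$$\rho_1',\,\rho_1=\Sigma/2\pm e\bar\mu_2,\qquad \rho_2',\,\rho_2=\Sigma/2\mp e\bar\mu_1.$$
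Hence
$$\Delta_1(\rho\,d\mu)=\Sigma\,d\nu+2e\bar\mu_2\,d\bar\mu_1,\qquad \Delta_2(\rho\,d\mu)=-\Sigma\,d\nu-2e\bar\mu_1\,d\bar\mu_2.$$
By (7) and (8), the contribution of the crossing equals $(\Delta_1+\Delta_2)\big((\Gamma/2-a)\,d\mu\big)$.

In the sum over crossings the terms with $\Gamma$ cancel. Restoring the terms with $P_s$, we obtain
$$d\Omega_{w,y}=\sum_\alpha\Big(a_\alpha^{\rm head}-a_\alpha^{\rm tail}-2\sum_{s\text{ on }\alpha}\pm\varepsilon_sP_s\Big)d\mu_\alpha.$$
This vanishes on all flows exactly when its coefficients form a coboundary. Replacing $(o,u)$ by $(o+c,u-c)$ adds $c$ to all four heights at a crossing. Such changes remove any coboundary.

**(b)** At this point $\ell_s=-1/2$ for the factors $\langle N\pm\mu\rangle$, so each of them contributes $-y_s/2=-2P_s$ to $\Omega_{w,y}$. A crossing contributes $-e\nu$ through $Q$ and $-|\nu|$ through $\{\nu\}!$. The closing arcs contribute $2\sum\mu_\alpha=2(r_+-r_-)$.

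**(c)** We may differentiate in $n_i$ with the weights fixed. The function $\partial_wQ$ contributes nothing. On an arc of $L_i$ all numbers $|\ell_s[w]|$ equal $|\mu_\alpha|/2$, and there are as many numerators as denominators. Only the terms $-\varepsilon_sy_s/2$ remain. □

### 3.2. Standard surfaces

Regard $S^3$ as the suspension of the diagram sphere, with an upper and a lower pole. The graph dual to the diagram has a vertex in each region, an edge across each arc and a square around each crossing. Their suspensions are called *posts*, *walls* and *blocks*.

Remove a thin neighbourhood of the link. A wall becomes a bigon with one hole, bounded by two posts. Thicken each wall to a *slab*, keeping its posts fixed.

A *standard system* in a wall is a collection of disjoint arcs of the following kinds:

- $h_+$ arcs joining the two posts above the hole, and $h_-$ arcs joining them below it;
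- $N$ arcs joining the hole to the posts;
- *folds*, which go from one post around the hole and back to that post.

If there are folds, then they and the $N$ arcs all end on the same post. Let $\rho$ be the total number of endpoints on the posts, and let $\mu$ be the number on the right minus the number on the left. With $M=\max(N,|\mu|)$, there are $(M-N)/2$ folds and $h_++h_-=(\rho-M)/2$. So the system is determined by $N,\rho,\mu$ and its height $a=h_+-h_-$.

A loop based at the upper pole and surrounding the hole meets the system minimally in
$$2h_++M=\tfrac12(\rho+M)+a$$
points. For the lower pole the number is $\tfrac12(\rho+M)-a$. These are the formulas (8).

In a block, draw the upper loop on the two walls of the overpassing strand and the lower loop on the other two walls. Sweep the punctured monogons bounded by the loops along the strands. Remove these two product regions and collapse the trace of each loop to the loop itself.

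What remains is a tetrahedron whose vertices are identified in pairs with the poles. Its three pairs of opposite edges are the north and south posts, the east and west posts, and the two loops. This is the central tetrahedron of the five-term decomposition [CM].

A *piercing* is a cobordism between standard systems with $|\mu|=N$ that moves one arc from above the hole to below it, or conversely. It changes the height by $\pm2$.

- If $N=0$, the arc sweeps across the hole and leaves a meridian as a boundary circle.
- If $N>0$, all $N$ arcs leave the hole on one side. Push the moving arc around the other side, and join it by one saddle to the farthest of those $N$ arcs. Sliding the endpoints around the hole makes the system standard again.

**Definition 3.2.** A compact, properly embedded surface in the link exterior is *standard* if

- it misses the poles and meets the walls in standard systems, with $N=0$ along $L$;
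- in each block it consists of normal triangles and quadrilaterals in the tetrahedron, and of products in the two monogon regions;
- in each slab it is a finite, possibly empty, sequence of piercings. ■

**Lemma 3.3.** **(a)** *A positive multiple of any balanced direction is realized by a standard surface $S$. It meets the posts in $r$ points and the loops in $o,u$ points, and has $P_s$ piercings for each factor $s$ on an arc.*

**(b)** *The Euler characteristic of a standard surface is*
$$\chi(S)=r_++r_--\sum_{\rm crossings}\max(e\nu,0)-\#\{\text{piercings}\}.$$

**(c)** *In (a), let $S'$ be the union of the components with no boundary on the torus of $A$. Then $S'$ realizes a balanced direction subordinate to $(w,y)$, with $w'_m=0$.*

*Proof.* **(a)** Choose $o,u$ by Lemma 3.1a. By (6), (7) and $g\nu=0$, the two largest of the sums $r_N+r_S$, $r_E+r_W$, $o+u$ are equal. The six edge numbers of the tetrahedron are therefore those of $|\nu|+g$ quadrilaterals of a single type, together with a rational combination of the four triangles.

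Add a large constant $c$ to all numbers $r,o,u$. This preserves (6)–(9) and adds $c/2$ to $h_\pm$ and to each number of triangles. All these numbers become non-negative. Now multiply by a common denominator.

The normal discs match the standard systems in the walls, because normal arcs in a triangle are determined by their numbers of endpoints. Along either strand, the systems in the two monogons agree, because they are determined by $N$ and by $o$ or $u$. Finally, (9) says that the prescribed piercings join the two systems bounding each slab. For large $c$ there are enough arcs on both sides of the hole to perform them.

**(b)** Remove small discs around the $r_++r_-$ points on the two extreme posts. Going once around the braid cuts the rest of $S$ into a cyclic sequence of cobordisms. We add their Euler characteristics relative to their incoming boundaries.

A product contributes 0 and a piercing contributes $-1$. The two incoming faces of a tetrahedron share the south post. A normal disc meets their union in one arc, unless it is a quadrilateral missing the north and south posts. Such a quadrilateral meets it in two arcs and contributes $-1$. By (6) there are $\max(e\nu,0)$ of them.

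**(c)** The surface $S'$ is standard with $N'=0$. Its intersections with the posts define a flow $\mu'$, hence a vector $w'$ with $w'_m=0$. Its piercings define $P'_s$, and its quadrilaterals missing both loops define $g'$. Counting intersections shows that (7)–(9) hold, so $(w',y')$ is balanced by Lemma 3.1a.

If $\mu'_\alpha\ne0$, then $S'$ has folds on that wall. These are folds of $S$, so $|\mu_\alpha|>N_\alpha$ and $\mu_\alpha\mu'_\alpha>0$. Every quadrilateral or piercing of $S'$ is also one of $S$. These are exactly the conditions for being subordinate. □

### 3.3. Discs from exponents

**Proposition 3.4.** *Let $p_1,\dots,p_r\ge0$ be integers with sum $p$. Suppose that*
$$D(n)=2+2\sum p_i(n_i-1)$$
*is an exponent of $J_{A\cup L}(m,n)$. Then $A$ bounds an embedded disc meeting $L$ transversally in at most $p$ points.*

*Proof.* Take the direction from Proposition 2.4, rescale it, and realize it by a standard surface $S$. Put $N=w_m>0$. Write $S=S'\sqcup S''$, with $S'$ as in Lemma 3.3c.

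By Proposition 2.4b the direction of $S'$ is zero. So $S'$ has no piercings and meets all posts in the same number $r'\le r_-$ of points. Lemma 3.3b gives $\chi(S')=2r'$. Lemmas 3.3b and 3.1b and Proposition 2.4a now give
$$\chi(S'')\ge\chi(S)-2r_-=\tfrac12N(D(0)+\theta)\ge N(1-p).$$
By Lemma 3.1c there are at least $Np_i$ piercings on $L_i$. So the total number $P$ of piercings on $L$ is at least $Np$, and they all belong to $S''$.

Cap their boundary circles by meridian discs of $L$. The resulting surface $\hat S$ in the exterior of $A$ satisfies
$$\chi(\hat S)\ge N+(P-Np)\ge N.$$
Every component of $\hat S$ has boundary. The boundary runs monotonically along $A$ and meets a meridian in $N$ points, so it has at most $N$ circles. Thus $\chi(\hat S)\le N$.

Equality holds throughout. Hence $P=Np$, and $\hat S$ consists of $N$ discs, each bounded by a longitude of $A$. One of them meets $L$ in at most $p$ points. □

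## 4. From monic links to closed braids

### 4.1. Links in a thickened torus

Let $K$ be the core of $V$, with $\operatorname{lk}(A,K)=1$. The exterior $\mathbb T$ of the Hopf link $A\cup K$ is a thickened torus. A curve in $\mathbb T$ has *class* $(a,b)$ if its linking numbers with $A$ and $K$ are $a$ and $b$. Each $\gamma\in SL_2(\mathbb Z)$ gives a linear homeomorphism of $\mathbb T$, and so acts on framed links in $\mathbb T$.

The next lemma is a form of the description of the skein algebra of the torus by Frohman and Gelca [FG].

**Lemma 4.1.** *Let $L\subset\mathbb T$ be a framed link coloured by $n$. There is a finitely supported even function $\psi_n$ on $\mathbb Z^2$ such that*
$$J_{A\cup K\cup L}(m,l,n)=\sum_{a,b}\psi_n(a,b)\,q^{2bl+ab}\,[m(l+a)].\tag{10}$$
*The same formula holds for $\gamma L$ with $\psi_n\circ\gamma^{-1}$ in place of $\psi_n$.*

*Proof.* Suppose first that (10) holds for $L$. A positive twist along the disc of $A$ multiplies the coefficient of $[mk]$ by $q^{k^2-1}$. After restoring the framing of $K$, the summand in (10) has been multiplied by $q^{2al+a^2}$. This is the substitution $(a,b)\mapsto(a,b+a)$, which is also the action of the twist on classes.

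Since $\psi_n$ is even, the right side of (10) is preserved by exchanging $m$ with $l$ and transposing $\psi_n$. So the twist along the disc of $K$ acts by $(a,b)\mapsto(a+b,b)$. The two twists generate $SL_2(\mathbb Z)$, which proves the second claim.

Parallel meridians of $K$, coloured by 2, multiply $[ml]$ by a power of $q^{2l}+q^{-2l}$. This has the form (10). By the second claim, (10) then holds for parallel essential curves of any slope. Cabling and the skein relation for colour 2 reduce every $L$ to a linear combination of such systems. □

### 4.2. Tilting the meridian disc

Consider an algebra of Laurent polynomials over a field, whose variables commute up to non-zero scalars. For a linear form $u$ on exponents, let $\operatorname{in}_uP$ be the part of $P$ on which $u$ is largest. The following fact is standard for commuting variables [MS].

**Lemma 4.2.** *Let $\mathcal J$ be a left ideal and let $u,v$ be linear forms. For all sufficiently large $j$, every form $\operatorname{in}_{ju+v}P$ with $P\in\mathcal J$ is a linear combination of forms $\operatorname{in}_v\operatorname{in}_uP'$ with $P'\in\mathcal J$.*

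*Proof.* Add a central variable $x_0$ on which $u$ and $v$ vanish. Let $\mathcal J^h$ be spanned by the homogeneous polynomials that lie in $\mathcal J$ when $x_0=1$. Every element of $\mathcal J$, after multiplication by a monomial, comes from this left ideal. So it suffices to treat its homogeneous elements.

Order monomials by $u$, then by $v$, then lexicographically. By Dickson's lemma there are finitely many homogeneous $g_i\in\mathcal J^h$ whose leading monomials divide all leading monomials of $\mathcal J^h$. Each homogeneous part of $\mathcal J^h$ is finite-dimensional. So it has a basis of monomial multiples of the $g_i$ with distinct leading monomials.

For large $j$ we have $\operatorname{in}_{ju+v}g_i=\operatorname{in}_v\operatorname{in}_ug_i$ for all $i$. The same then holds for all basis elements. These initial forms have distinct leading monomials, so they are linearly independent. The initial form of any combination of basis elements is therefore a combination of theirs. □

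**Lemma 4.3.** *Let $L\subset\mathbb T$ have components of classes $(1,\lambda_i)$. Put*
$$x(n)=(a(n),b(n))=\sum_i(n_i-1)(1,\lambda_i).$$
*Suppose that, for every $n$, the point $x(n)$ is the only point of the support of $\psi_n$ with $a\ge a(n)$. Then, for large $j$, there are annuli $S_+$ and $S_-$ joining the two boundary tori of $\mathbb T$ such that*

- *$S_\pm$ has intersection number $ja\pm b$ with a curve of class $(a,b)$;*
- *all intersections of $S_\pm$ with $L$ are positive.*

*Proof.* Extend $\psi_n$ by zero to $(\frac12\mathbb Z)^2$. Consider the algebra over $\Bbbk(q^n)$ generated by the multiplications by $q^{\pm a/2}$, $q^{\pm b/2}$ and by the operators $U_v$ that translate supports by $v\in(\frac12\mathbb Z)^2$. A linear form on the plane grades this algebra: it is evaluated at $v$ for $U_v$, and multiplications have degree 0.

Let $\mathcal J$ consist of the operators that kill all $\psi_n$ after multiplication by a suitable non-zero polynomial in $q^n$. Define $\mathcal J_0$ in the same way for the delta functions at $x(n)$. Both are left ideals.

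Let $P=\sum U_vp_v\in\mathcal J$, where the $p_v$ are multiplication operators. Then $\operatorname{in}_{\pm b}\operatorname{in}_aP$ is a single summand $U_vp_v$. Evaluating $P\psi_n=0$ at $x(n)+v$ shows that $p_v$ vanishes at $x(n)$. So this summand lies in $\mathcal J_0$. By Lemma 4.2,
$$\operatorname{in}_{ja\pm b}P\in\mathcal J_0\qquad\text{for all }P\in\mathcal J\tag{11}$$
once $j$ is large. Fix such a $j>\max|\lambda_i|$.

Choose $\gamma\in SL_2(\mathbb Z)$ with first row $(j,\pm1)$. Put $\tilde\psi_n=\psi_n\circ\gamma^{-1}$ and $\gamma x(n)=(\tilde a(n),\tilde b(n))$. In the new coordinates, (11) says that the $a$-initial form of any operator killing all $\tilde\psi_n$ kills the delta functions at $\gamma x(n)$.

We claim that $2l+2\tilde a(n)$ is an exponent of $\tilde J=J_{A\cup K\cup\gamma L}(m,l,n)$. By (10),
$$\{1\}\tilde J=G_+-G_-,\qquad G_\pm=\sum_{a,b}\tilde\psi_n(a,b)\,q^{\pm2m(l+a)+2bl+ab}.$$
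Let $P$ annihilate $\tilde J$ as in Definition 2.2, and let $P_0\ne0$ be its coefficient of $t^0$. The function $q^{4ml}$ is not a rational function of $q^m$ and $q^l$, so $P$ kills $G_+$ by itself.

On the coefficients of $G_+$, the operators $t$, $q^l$ and $\sigma$ act as
$$U_{(1/2,0)}\,q^{-b/2},\qquad U_{(0,1/2)}\,q^{-a/2},\qquad U_{(0,1)}\,q^{a}.$$
Only the first has non-zero $a$-degree. So the $a$-initial form of $P$ is $P_0$, and it kills the delta functions at $\gamma x(n)$. This means that $P_0$ vanishes at $\sigma=q^{2l+2\tilde a(n)}$, which proves the claim.

Now $\tilde a(n)=\sum(j\pm\lambda_i)(n_i-1)$. By Proposition 3.4, the axis bounds a disc meeting $K\cup\gamma L$ in at most $1+\sum(j\pm\lambda_i)$ points. This is the total linking number with $A$. So all intersections are positive, and the disc meets $K$ once. Intersect it with $\mathbb T$ and apply $\gamma^{-1}$ to get $S_\pm$. □

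### 4.3. Straightening one strand

We use the uniqueness of fibres in the following form.

**Lemma 4.4.** *Let $L\subset V$ be isotopic to a closed braid. Any non-empty family of disjoint meridian discs that meet $L$ only positively cuts $(V,L)$ into braids.*

*Proof.* The punctured discs represent the class of the fibre in the exterior of $L$ and have the same Euler characteristic as the fibre. Such surfaces are isotopic to the fibre, and disjoint ones cut the exterior into products [T, W]. □

**Lemma 4.5.** *Let $L\subset\mathbb T$ be isotopic in $V$ to a closed braid. Suppose that annuli $S_\pm$ as in Lemma 4.3 exist. Then $K\cup L$ is isotopic to a closed braid.*

*Proof.* Make the boundary curves of $S_\pm$ straight, and make the annuli transverse, with $S_+\cap S_-$ disjoint from $L$. On each boundary torus they meet in $2j$ points of the same sign. So $S_+\cap S_-$ consists of $2j$ arcs joining the two tori, and of circles that bound discs in both annuli.

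Take a circle innermost in $S_+$. The discs it bounds in $S_+$ and $S_-$ form a sphere, whose intersection number with $L$ is zero. Each disc meets $L$ with constant sign, so they meet $L$ equally often. Replace the disc in $S_-$ by a parallel copy of the disc in $S_+$. The geometric and algebraic intersection numbers of $S_-$ with $L$ are unchanged, so all intersections remain positive. Repeating this removes all circles.

Now $S_+$ cuts $\mathbb T$ into a solid torus, and the rectangles of $S_-$ are meridian discs of it. Hence there is a product structure $\mathbb T=T^2\times[0,1]$ in which both annuli are products of straight curves with $[0,1]$.

Smooth the crossings of the two curves according to their orientations, in neighbourhoods so small that $L$ is not affected. We get $2j$ parallel curves, each dual to the form $a$. Every annulus between consecutive curves contains a smoothed crossing, because the original curves cut $T^2$ into discs. The short arc across that crossing joins the two sides of the annulus. Its product with $[0,1]$ is a rectangle disjoint from $L$.

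Multiply the $2j$ curves by $[0,1]$ and extend them across the neighbourhood of $K$. They become meridian discs of $V$ that meet $K$ once and meet $L$ only positively. They cut $V$ into balls, and in each ball $L$ is a braid by Lemma 4.4.

In each ball, the rectangle joins the arc of $K$ to $\partial V$ and has one side on each of the two discs. Cutting the exterior of $K\cup L$ along it gives a copy of the exterior of $L$ in that ball, which is a product. Regluing the rectangle preserves the product structure from one disc to the other. So $K\cup L$ is a braid in every ball.

Thus $V$ has a fibration by meridian discs that is positively transverse to $K\cup L$. Such a fibration is isotopic to the standard one. □

### 4.4. Proofs of the theorems

Let $L$ be the closure of a string tangle $T$ with trivial permutation. Then $c_k(L;n)=0$ for $k>\kappa(n)$, and $c_{\kappa(n)}(L;n)=c_T(n)$. Put
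$$\lambda_L(n)=2\sum_{i<j}\operatorname{lk}(L_i,L_j)(n_i-1)(n_j-1).$$
If $T$ is a braid, then (5) gives $c_T=q^{\lambda_L}$.

For any $T$, to first order in $h$, a crossing change between two strands alters $c_T$ by $\pm2h(n_i-1)(n_j-1)$. The effect of a self-crossing change is cancelled to first order by the framing correction. So $c_T=1+\lambda_Lh+O(h^2)$. In particular, if $c_T(n)$ is a unit, then it equals $q^{\lambda_L(n)}$.

*Proof of Theorem 1.3.* Closed pure braids are monic by the remarks above.

Conversely, let $L$ be monic. Then $J_{A\cup L}(m,n)$ has degree $2\kappa(n)$ in $q^m$. Proposition 3.4 gives a meridian disc meeting each component once. So $L$ is the closure of a string tangle, and $c_{\kappa(n)}=q^{\lambda_L(n)}$. Setting colours equal to 1 shows that all sublinks are monic. We use induction on the number of components.

For one component we have $J_{A\cup L}(m,l)=[ml]$, hence $J_L(l)=[l]$. Apply Proposition 3.4 to the knot $L$ alone: it bounds a disc in $S^3$. So the one-strand tangle is trivial and $L$ is isotopic to the core.

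For several components, move the first one to the core $K$ and write $L=K\cup L'$. By induction $L'$ is isotopic in $V$ to a closed braid. Colour $K$ by $l$ and $L'$ by $n$. For large $l$, formula (10) gives
$$c_{l+a}(L;l,n)=\sum_b\psi_n(a,b)\,q^{2bl+ab}.$$
In the notation of Lemma 4.3, this vanishes for $a>a(n)$. For $a=a(n)$ it is $q^{2b(n)l}$ times a non-zero factor independent of $l$. The functions $l\mapsto q^{2bl}$ are linearly independent, so the hypothesis of Lemma 4.3 holds for $L'$. Lemma 4.5 completes the induction. □

*Proof of Theorem 1.4.* If some component of $L$ has winding number at most 0, take the indicator function of the homotopy class of $L$, which has order 0.

Otherwise let $d$ be a common multiple of the winding numbers. The preimage $\tilde L$ of $L$ in the $d$-fold cover of $V$ is pure. We show first that it is not isotopic to a closed braid.

Suppose that it is. Then the exterior of $L$ is irreducible, because it has an irreducible finite cover. The kernel of the winding number homomorphism on its fundamental group is the group of the fibre of that cover. This group is free of rank $p$, where $p$ is the total winding number of $L$.

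By Stallings' theorem [St], the exterior of $L$ fibres over $S^1$ with this kernel as the group of the fibre. The fibre has Euler characteristic $1-p$. Its boundary consists of one meridian of $V$ and $p$ meridians of $L$, so it is a punctured disc. Then $L$ is isotopic to a closed braid, a contradiction.

By Theorem 1.3, there are $n$, $k\ge\kappa(n)$ and $i$ such that the coefficient of $h^i$ in
$$c_k(\tilde L;n)-\delta_{k,\kappa(n)}\,q^{\lambda_{\tilde L}(n)}$$
is non-zero. For a link homotopic to $L$, let $v$ be the sum of the squares of this coefficient over all orderings of the components of its preimage. On all other links put $v=0$. Then $v(L)>0$, and $v$ vanishes on closed braids.

The coefficient is a Vassiliev invariant of ordered links in the cover, and so is its square. A crossing change in $V$ lifts to $d$ crossing changes. Performing these one at a time expresses an alternating sum over $N$ double points in $V$ as a combination of alternating sums over $N$ double points in the cover. Hence $v$ is a Vassiliev invariant. □

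*Proof of Theorem 1.5.* The inverse braid shows that (a) implies (b). The highest weight space is a direct summand of rank 1, so (b) implies (c).

Assume (c), and let $T^d$ have trivial permutation. The scalar $c_{T^d}(n)$ is a product of units, so the closure of $T^d$ is monic. By Theorem 1.3 it is isotopic to a closed braid. Lemma 4.4, applied to the discs between the copies of $T$, proves (a).

Finally, let $T$ have the same Vassiliev invariants as a braid $\beta$. They have the same permutation, and $c_T(n)=c_\beta(n)$ for all $n$. So $T$ is a braid. The pure braid $T\beta^{-1}$ has the same Vassiliev invariants of string links as the trivial braid. These invariants separate pure braids [BN], so $T$ is isotopic to $\beta$. □
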